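\documentclass{amsart}
\usepackage{amsmath, amsthm, amsfonts, hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ve}{\mathbf{e}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\osc}{\operatorname*{osc}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Anisotropic MCF of entire continuous graphs]
{Anisotropic mean curvature flow of entire continuous graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Ecker and Huisken, an entire locally Lipschitz graph has a smooth mean curvature flow for all time, whatever its growth at infinity. For the anisotropic mean curvature flow, the interior gradient estimate behind this theorem has been available only when the anisotropy satisfies a smallness condition and a symmetry condition. We remove both conditions. For every smooth elliptic anisotropy, in every dimension, we bound the gradient locally in terms of the oscillation, with the optimal rate $e^{C/t}$ as $t\to0$. It follows that every entire continuous graph has a smooth graphical evolution for all time. The results allow a constant driving force and an explicit open class of mobilities, which always contains the natural mobility. For surfaces in $\R^3$ the mobility is arbitrary.
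\end{abstract}

\maketitle

\section{Introduction}

The mean curvature flow (MCF) of entire Lipschitz graphs in $\R^{n+1}$ was studied by Ecker and Huisken in \cite{EH89}. In \cite{EH91} they localized their estimates and showed that every entire \emph{locally} Lipschitz graph has a smooth evolution for all time. In contrast with the heat equation, no growth condition is needed. Evans and Spruck \cite{ES92} found an interior gradient estimate that depends only on the height, and Colding and Minicozzi \cite{CM04} obtained its sharp form. Allmann, Lin and Zhu \cite{ALZ} proved the analogue of the Ecker--Huisken theorem for radial graphs in hyperbolic space moving with speed $H-\sigma$. They combine the equation for the support function of a Killing field with a space-time cut-off function. This gives a gradient estimate that does not see the behavior at infinity, and the flow is then built by exhaustion.

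Here we take up the same question for the anisotropic flow. An \emph{anisotropy} is a smooth function $\Phi:\R^{n+1}\setminus\{0\}\to(0,\infty)$, positively homogeneous of degree one, such that $D^2\Phi(\nu)$ is positive definite on $\nu^\perp$ for every unit vector $\nu$. A \emph{mobility} is any smooth function $\Psi:\R^{n+1}\setminus\{0\}\to(0,\infty)$ that is positively homogeneous of degree one. Neither is assumed to be even. The first variation of the energy $\int_\Sigma\Phi(\nu)\,d\mu$ is given by the anisotropic mean curvature $H=-\Div_\Sigma D\Phi(\nu)$. We consider hypersurfaces $\Sigma_t$ moving with normal velocity
\begin{equation}\label{flow}
V=\Psi(\nu)\,(H-\sigma),
\end{equation}
where $\sigma\in\R$ is a constant driving force. The choice $\Psi=\Phi$ is called the natural mobility. With $\sigma=0$ it gives the mean curvature flow of the Finsler geometry defined by $\Phi$, see \cite{BP96}.

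Suppose that $\Sigma_t$ is the graph of $u(\cdot,t)$, with upward normal $\nu=(-Du,1)/W$, where $W=\sqrt{1+|Du|^2}$. Then \eqref{flow} becomes
\begin{equation}\label{pde}
u_t=\Psi(-Du,1)\Big(\sum_{i,j=1}^n\Phi_{ij}(-Du,1)\,u_{ij}-\sigma\Big),
\end{equation}
a parabolic equation that degenerates as $|Du|\to\infty$.

For stationary solutions, interior gradient estimates for general $\Phi$ go back to Ladyzhenskaya and Ural'tseva \cite{LU70} and Simon \cite{Sim76}. Much less is known for the flow. Clutterbuck \cite{Clu07} proved an estimate interior in space and time, for $\Psi=\Phi$ and $\sigma=0$, under two restrictions: the third derivatives of $\Phi$ satisfy a smallness condition, and $\Phi$ is symmetric under reflection in the horizontal hyperplane. Andrews and Clutterbuck \cite{AC09} treated general anisotropies, but their estimates are not local in space. Cesaroni, Kr\"oner and Novaga \cite{CKN21} developed the theory of entire graphs for globally Lipschitz data. Closeness to the isotropic case is also assumed in the recent gradient estimates of Cui and Yip \cite{CY25} for boundary value problems. To our knowledge it has remained open, even for surfaces in $\R^3$, whether the interior gradient estimate and the Ecker--Huisken theorem hold for a general anisotropy.

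We show that they do. Let $\ve=\ve_{n+1}$ and $\Theta=\sqrt{\Phi\Psi}$. We call the mobility $\Psi$ \emph{admissible} if
\begin{equation}\label{adm}
\tr\big(D^2\Phi(\nu)\,B\,D^2\Theta(\nu)\,B\big)>0
\end{equation}
for every unit vector $\nu\perp\ve$ and every symmetric matrix $B\neq0$ with $B\nu=B\ve=0$ and $\tr(D^2\Phi(\nu)B)=0$. The natural mobility is always admissible, since then $\Theta=\Phi$. If $n\le2$ there is no such $B$, so every mobility is admissible.

\begin{theorem}\label{main}
Let $n\geq1$ and $\sigma\in\R$, let $\Phi$ be any anisotropy, and let $\Psi$ be admissible (for instance $\Psi=\Phi$, or $n\le 2$ and $\Psi$ arbitrary). For every continuous $u_0:\R^n\to\R$, equation \eqref{pde} has a solution
$$u\in C^\infty(\R^n\times(0,\infty))\cap C^0(\R^n\times[0,\infty))$$
with $u(\cdot,0)=u_0$. If $u_0$ is locally Lipschitz, then on compact subsets of $\R^n\times[0,\infty)$ the solution is Lipschitz in $x$ and $\frac12$-H\"older in $t$.
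\end{theorem}

The theorem rests on the following estimate.

\begin{theorem}\label{grad}
Let $\Phi$ be any anisotropy and let $\Psi$ be admissible. Let $u$ be a smooth solution of \eqref{pde} in $B_r(x_0)\times(0,T]$ with oscillation at most $\omega$, and suppose that $|\sigma|r\le1$. Then
\begin{equation}\label{gradest}
\log W(x_0,T)\le C\Big(1+\frac{\omega^2}{T}+\frac{\omega^2}{r^2}\log\Big(e+\frac{\omega}{r}\Big)\Big),
\end{equation}
where $C$ depends only on $n$, $\Phi$ and $\Psi$.
\end{theorem}

For $\sigma=0$ the estimate is scale invariant, and this has two further consequences. The second extends the convergence results of \cite{EH89, CKN21} to data with no gradient bound.

\begin{corollary}\label{cor}
Let $\Phi$ be any anisotropy, let $\Psi$ be admissible, and let $\sigma=0$.
\begin{enumerate}
\item[(i)] A smooth solution on $\R^n\times(-\infty,0]$ with $|u|\le K(1+|x|+|t|^{1/2})$ for some $K$ is an affine function of $x$ alone.
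\item[(ii)] Let $u$ be a solution on $\R^n\times[0,\infty)$, continuous up to $t=0$ and smooth for $t>0$. Suppose that $\lambda^{-1}u(\lambda x,0)$ converges locally uniformly to a Lipschitz function $g$ as $\lambda\to\infty$. Then $\lambda^{-1}u(\lambda x,\lambda^2t)$ converges in $C^\infty_{\rm loc}(\R^n\times(0,\infty))$ to a self-similarly expanding solution with initial value $g$.
\end{enumerate}
\end{corollary}

\begin{remark}
Condition \eqref{adm} holds whenever the restriction of $\Theta$ to $\ve^\perp$ is itself an anisotropy. This is so if $\Psi/\Phi$ is constant on $\ve^\perp$. It is also so for the Euclidean mobility $\Psi=|\cdot|$, provided that the restriction $\phi$ of $\Phi$ to the unit sphere of $\ve^\perp$ satisfies $\max\phi\le\sqrt3\min\phi$. Indeed, convexity gives $\phi^2+|\nabla\phi|^2\le(\max\phi)^2$ on this sphere, so $|\nabla \phi|^2\le2\phi^2$, and
$$2\sqrt\phi\,\big(\nabla^2\sqrt\phi+\sqrt\phi\,I\big)=(\nabla^2\phi+\phi I)+\Big(\phi I-\frac{\nabla\phi\otimes\nabla\phi}{2\phi}\Big)>0 .$$
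\end{remark}

\begin{remark}
The term $\omega^2/T$ in \eqref{gradest} is optimal for every $\Phi$ and $\Psi$, see Proposition \ref{sharp}. For the isotropic MCF the logarithm in the last term can be omitted \cite{CM04}. We do not know whether it can be omitted in general, nor whether \eqref{adm} is needed when $n\ge3$. Theorem \ref{main} makes no assertion about uniqueness.
\end{remark}

Our scheme is that of \cite{EH91, ALZ}: we bound the support function $\langle\nu,\ve\rangle$ from below by means of a space-time cut-off function, and then exhaust. As in \cite{Kor86, CM04}, the cut-off function depends on the height. The obstacle is that the third derivatives of $\Phi$ create a drift as large as the second fundamental form, which the pointwise argument absorbs only when they are small. We therefore integrate, as in the elliptic theory \cite{BDM69, LU70, Sim76}.

Two observations make this work. First, the function $v=\Theta(\nu)/\langle\nu,\ve\rangle$ satisfies an equation whose second order part is exactly a divergence with respect to $\Phi(\nu)\,d\mu$. Second, a factor $e^{\lambda x_{n+1}}$ in the cut-off function makes the integral of $v^p$ decay at a rate comparable to $\lambda^2/p$, which for small $p$ outweighs the errors caused by the anisotropy. At a point where $\log W=L$ is very large, this decay, with $p$ of order $(\log L)/L$, contradicts a mean value inequality for large powers of $W$. Playing a mean value inequality against weak integral information is an idea familiar from \cite{Dom57, BG72}.

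Section \ref{prelim} contains the evolution equations and a height estimate. Theorem \ref{grad} is proved in Section \ref{interior}, and the higher derivatives are estimated in Section \ref{higher}. In Section \ref{proofs} we prove Theorem \ref{main} and Corollary \ref{cor}, and show that the rate in \eqref{gradest} is optimal.

\section{Preliminaries}\label{prelim}

Points of $\R^{n+1}$ are written $X=(x,z)$, and $Q_r(x,t)=B_r(x)\times(t-r^2,t]$. We write $D$ for Euclidean derivatives, and $\nabla$, $\Div$, $d\mu=W\,dx$ for the connection, divergence and measure of $\Sigma_t$. Integrals with no measure indicated are taken over $\Sigma_t$ with respect to $d\mu$. The symbol $\partial_t$ is the derivative along normal trajectories, while a subscript $t$ is a partial derivative at a fixed point. Homogeneous functions such as $\Phi$, $\Psi$, $\Theta$ and their derivatives are evaluated at $\nu$. Unless stated otherwise, $c$ and $C$ are positive constants depending only on $n$, $\Phi$, $\Psi$. The rescaling $u\mapsto r^{-1}u(rx,r^2t)$ preserves \eqref{pde}, except that $\sigma$ becomes $r\sigma$.

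Define the shape operator by $D_Y\nu=-AY$ for tangent $Y$, and extend it by $A\nu=0$. Put
$$a=D^2\Phi(\nu),\qquad S=aA,\qquad |Y|_a^2=\langle aY,Y\rangle,\qquad f=\langle\nu,\ve\rangle=W^{-1}.$$
Then $a\nu=0$, $H=\tr S$, and $|Y|_a$ is comparable to $|Y|$ for tangent $Y$. Both $\tr(aA^2)$ and $\tr S^2=|a^{1/2}Aa^{1/2}|^2$ are comparable to $|A|^2$. We recall that
$$\partial_t\nu=-\nabla V,\qquad \partial_t\,d\mu=-V\tr A\,d\mu .$$
Since $-S$ is the differential of the map $D\Phi(\nu):\Sigma_t\to\R^{n+1}$, we have the Codazzi equation $(\nabla_YS)Y'=(\nabla_{Y'}S)Y$. Hence every tangent field $Y$ satisfies
\begin{equation}\label{codazzi}
\Div(SY)=\langle\nabla H,Y\rangle+\tr(S\circ\nabla Y).
\end{equation}

For linear $N$, the next formula is the parabolic form of the well-known anisotropic Jacobi equation for $\nu$, cf.\ \cite{CvdM04}.

\begin{proposition}\label{evol}
Let $N$ be smooth and positively homogeneous of degree one on $\R^{n+1}\setminus\{0\}$, and let $P_N=\tr(aA\,D^2N\,A)$. Along \eqref{flow},
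\begin{equation}\label{evolN}
\partial_tN=\Psi\big(\Div(a\nabla N)+\tr(aA^2)N-P_N\big)-(H-\sigma)\langle D\Psi,\nabla N\rangle .
\end{equation}
If $N>0$, then $w=\log(N/f)$ satisfies
\begin{equation}\label{evolw}
\partial_tw=\frac{\Psi}{N^2}\Big(\Div(N^2a\nabla w)-N^2|\nabla w|_a^2-NP_N\Big)-(H-\sigma)\langle D\Psi,\nabla w\rangle .
\end{equation}
\end{proposition}

\begin{proof}
The tangential part of $DN$ is $Y=DN-N\nu$. We have $\nabla N=-AY$ and $\nabla Y=NA-D^2N\,A$. Since $a\nabla N=-SY$, formula \eqref{codazzi} gives
$$\Div(a\nabla N)=-\langle\nabla H,DN\rangle-\tr(aA^2)N+P_N .$$
On the other hand,
$$\partial_tN=-\langle DN,\nabla V\rangle=-\Psi\langle DN,\nabla H\rangle-(H-\sigma)\langle DN,\nabla\Psi\rangle,$$
and $\langle DN,\nabla\Psi\rangle=-\langle DN,A\,D\Psi\rangle=\langle D\Psi,\nabla N\rangle$. This proves \eqref{evolN}.

Equation \eqref{evolN} applies to $f$, with $P_f=0$. From $f=Ne^{-w}$ we get
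$$\frac{\Div(a\nabla f)}{f}=\frac{\Div(a\nabla N)}{N}-\frac{\Div(N^2a\nabla w)}{N^2}+|\nabla w|_a^2 .$$
Inserting this in $\partial_tw=\partial_tN/N-\partial_tf/f$ yields \eqref{evolw}.
\end{proof}

To integrate by parts in the vertical direction we use the bounded vector field
$$Z=\Phi\,\ve-f\,D\Phi .$$
It is tangent, because $\langle D\Phi,\nu\rangle=\Phi$. For any function $\chi$ independent of $z$,
\begin{equation}\label{Zder}
\langle\nabla z,Z\rangle=\Phi-f\langle D\Phi,\ve\rangle,\qquad \langle\nabla\chi,Z\rangle=-f\langle D\Phi,D\chi\rangle .
\end{equation}

\begin{proposition}\label{Zprop}
We have $\Div Z=fH$ and $\Div(SZ-HZ)=f(\tr S^2-H^2)$.
\end{proposition}

\begin{proof}
For tangent $Y$,
$$\nabla_YZ=\langle\nabla\Phi,Y\rangle\ve^\top-\langle\nabla f,Y\rangle D\Phi^\top+fSY .$$
Since $\nabla\Phi=-A\,D\Phi$ and $\nabla f=-A\ve$, the traces of the first two terms cancel. So $\Div Z=fH$. Also $S\ve=-a\nabla f$ and $S\,D\Phi=-a\nabla\Phi$, whence
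$$\tr(S\circ\nabla Z)=-\langle a\nabla f,\nabla\Phi\rangle+\langle a\nabla\Phi,\nabla f\rangle+f\tr S^2=f\tr S^2 .$$
The second identity now follows from \eqref{codazzi} and the first.
\end{proof}

By a \emph{test function} we mean a smooth function $\zeta(X,t)$ that vanishes when $x$ lies outside a compact subset of the spatial domain of $u$.

\begin{lemma}\label{energy}
Suppose $|\sigma|\le1$. Let $N$ be $|\cdot|$ or $\Theta$, and put $w=\log(N/f)$ and $m=\Phi\Psi/N^2$. For $p\ge0$ and a test function $\zeta$, the function $h=e^{pw}\zeta^2$ satisfies
\begin{equation}\label{basic}
\begin{aligned}
\frac{d}{dt}\int h\Phi\le{}&-\int h\Big[\Big(p+\frac{p^2}{2}\Big)\Phi\Psi|\nabla w|_a^2+p\,mNP_N+cH^2\Big]\\
&+Cp\int h\,(|H|+|\nabla m|)\,|\nabla w|+\int e^{pw}\big[2\Phi\zeta\zeta_t+C(\zeta^2+|D\zeta|^2)\big].
\end{aligned}
\end{equation}
The constants do not depend on $p$.
\end{lemma}

\begin{proof}
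We have $\partial_t\Phi=-\langle D\Phi,\nabla V\rangle$ and $\Div(D\Phi^\top)=\Phi\tr A-H$. An integration by parts therefore gives
\begin{align*}
\frac{d}{dt}\int h\Phi&=\int\big(\Phi\,\partial_th+V\langle D\Phi,\nabla h\rangle-hVH\big)\\
&=\int ph\big(\Phi\,\partial_tw+V\langle D\Phi,\nabla w\rangle\big)-\int hVH+2\int e^{pw}\zeta\big(\Phi\zeta_t+V\langle D\Phi,D\zeta\rangle\big).
\end{align*}
We substitute \eqref{evolw} and use
\begin{align*}
\int phm\Div(N^2a\nabla w)={}&-p^2\int h\Phi\Psi|\nabla w|_a^2-p\int hN^2\langle a\nabla w,\nabla m\rangle\\
&-2p\int e^{pw}\zeta\,\Phi\Psi\langle a\nabla w,\nabla\zeta\rangle .
\end{align*}
Since $|\sigma|\le1$, we have $VH\ge2cH^2-C$ and $|V|+|H-\sigma|\le C(|H|+1)$. The terms that do not appear in \eqref{basic} are then bounded by the integral of
$$Ce^{pw}|\zeta|\,(|\zeta|+|D\zeta|)\,(p|\nabla w|+|H|+1).$$
By Young's inequality this is at most
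$$\tfrac12p^2h\Phi\Psi|\nabla w|_a^2+chH^2+Ce^{pw}(\zeta^2+|D\zeta|^2),$$
and \eqref{basic} follows.
\end{proof}

We close this section with the height estimate. For a smooth function $G(X,t)$, the Gauss formula gives
\begin{equation}\label{ambient}
\partial_tG-\Psi\tr(a\nabla^2G)=G_t-\Psi\tr(aD^2G)-\sigma\Psi\langle DG,\nu\rangle .
\end{equation}
Put $\beta=\max_{|\nu|=1}\Psi(1+\tr D^2\Phi)$ and $\rho(t)=2\sqrt{\beta t}+4\beta|\sigma|t$.

\begin{lemma}\label{height}
Let $u$ be a solution on $\R^n\times[0,T]$, continuous up to $t=0$ and smooth for $t>0$, with initial value $u_0$. Then for all $x_0\in\R^n$ and $t_0\in(0,T]$,
$$|u(x_0,t_0)-u_0(x_0)|\le\rho(t_0)+\osc_{B_{\rho(t_0)}(x_0)}u_0 .$$
\end{lemma}

\begin{proof}
Let $\rho=\rho(t_0)$, so that $\rho^2>2\beta(1+|\sigma|\rho)t_0$. Put
$$X_0=\Big(x_0,\ \rho+\sup_{B_\rho(x_0)}u_0\Big),\qquad G=|X-X_0|^2+2\beta(1+|\sigma|\rho)t .$$
Then $G\ge\rho^2$ on $\Sigma_0$, and the right side of \eqref{ambient} is positive wherever $G<\rho^2$. By the maximum principle $G\ge\rho^2$ on every $\Sigma_t$. Hence $X_0\notin\Sigma_t$ for $t\le t_0$, and $X_0$ stays above the graph. The lower bound is proved in the same way.
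\end{proof}

\section{Interior gradient estimates}\label{interior}

Until the proof of Theorem \ref{grad} at the end of this section, we assume that $|\sigma|\le1$ and that solutions are smooth on the closures of the cylinders considered. For a set $E$ in space-time we write $\mu(E)=\int_EW\,dx\,dt$.

\subsection{Large powers and area}
The first two results hold for every mobility. One is proved by Moser's iteration \cite{Mos64}.

\begin{proposition}\label{meanvalue}
There is $p_0=p_0(n,\Phi,\Psi)\ge1$ such that every solution in $Q_\delta=Q_\delta(x_0,t_0)$, $\delta\le1$, satisfies
$$W(x_0,t_0)^{p_0}\le C\delta^{-n-2}\iint_{Q_\delta}W^{p_0}\,d\mu\,dt .$$
\end{proposition}

\begin{proof}
By scaling we may take $\delta=1$. Use Lemma \ref{energy} with $N=|\cdot|$. Then $w=\log W$, $P_N=\tr(aA^2)\ge c|A|^2$ and $|H|+|\nabla m|\le C|A|$. Since
$$p|A||\nabla w|\le p^{-1/2}\big(p|A|^2+p^2|\nabla w|^2\big),$$
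there is $p_0\geq1$ such that, for all $p\ge p_0$, the function $g=W^{p/2}\zeta$ satisfies
\begin{equation}\label{large}
\frac{d}{dt}\int g^2\Phi+c\int\big(|\nabla g|^2+|A|^2g^2\big)\le C\int W^p\big(|\zeta\zeta_t|+\zeta^2+|D\zeta|^2\big).
\end{equation}

The Michael--Simon inequality \cite{MS73} states that
$$\|\psi\|_{L^{n/(n-1)}(\Sigma_t)}\le C(n)\int\big(|\nabla\psi|+|\tr A|\,\psi\big)$$
for compactly supported $C^1$ functions $\psi\ge0$. (For $n=1$ it is elementary, with the supremum norm on the left.) Let $\gamma=1+1/n$. Taking $\psi=g^2$ and using H\"older's inequality, we get
\begin{equation}\label{sob}
\int g^{2\gamma}\le C\Big(\int g^2\Big)^{1/n}\int\big(|\nabla g|^2+|A|^2g^2+g^2\big).
\end{equation}

Let $r_k=\frac12+2^{-k-1}$ and $I_k=\iint_{Q_{r_k}}W^{p_0\gamma^k}d\mu\,dt$. Choose $\zeta(x,t)\in[0,1]$ equal to $1$ on $Q_{r_{k+1}}$ and to $0$ near the parabolic boundary of $Q_{r_k}$, with $|\zeta_t|+|D\zeta|^2\le C4^k$. Then \eqref{large} and \eqref{sob} with $p=p_0\gamma^k$ give $I_{k+1}\le(C4^kI_k)^\gamma$. Hence $I_k^{\gamma^{-k}}\le CI_0$ for all $k$. Letting $k\to\infty$ gives $\sup_{Q_{1/2}}W^{p_0}\le CI_0$.
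\end{proof}

The other is a time-integrated anisotropic version of the area bound in \cite{CM04}.

\begin{lemma}\label{area}
If $u$ is a solution in $Q_{2r}$, $r\le1$, with $0\le u\le M$, then $\mu(Q_r)\le Cr^n(r+M)^2$.
\end{lemma}

\begin{proof}
By scaling we may take $r=1$. Fix $\eta(x,t)\in[0,1]$ equal to $1$ on $Q_1$ and to $0$ near the parabolic boundary of $Q_2$. Let $I=\iint\eta^2d\mu\,dt$. Lemma \ref{energy} with $p=0$ and $\zeta=\eta^2$ gives $\iint H^2\eta^4d\mu\,dt\le CI$.

Next we expand $\int\Div(z\eta^2Z)=0$ by means of \eqref{Zder} and Proposition \ref{Zprop}. Since $f\,d\mu=dx$, we find
$$\int\eta^2\,d\mu\le C\int_{B_2}\big(1+M+M|H|\eta^2\big)\,dx .$$
We integrate in time and apply the Cauchy--Schwarz inequality, using $dx\le d\mu$. This gives $I\le C(1+M)+CM\sqrt I$, so $I\le C(1+M)^2$.
\end{proof}

\subsection{Small powers}
From now on in this section $\Psi$ is admissible, and
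$$v=\Theta/f,\qquad w=\log v .$$
Note that $cW^p\le v^p\le CW^p$ for $0\le p\le1$. The reason for this choice of $v$ is that $m\equiv1$ in Lemma \ref{energy}.

\begin{proposition}\label{small}
There is $p_1=p_1(n,\Phi,\Psi)\in(0,1]$ such that, for $0<p\le p_1$ and every test function $\zeta$, the function $h=v^p\zeta^2$ satisfies
$$\frac{d}{dt}\int h\Phi+c\int h\big(p|\nabla w|^2+H^2\big)\le\int v^p\big[2\Phi\zeta\zeta_t+C(\zeta^2+|D\zeta|^2)\big].$$
\end{proposition}

\begin{proof}
Consider the compact set of pairs $(\nu,A)$, where $\nu$ is a unit vector with $f=\langle\nu,\ve\rangle\ge0$ and $A$ is a symmetric matrix with $A\nu=0$ and $|A|=1$. By \eqref{adm}, $P_\Theta$ is positive at every point of this set where the nonnegative function $H^2+f|A|^2+|A\ve|^2$ vanishes. By compactness and homogeneity in $A$,
$$\Theta P_\Theta+C\big(H^2+f|A|^2+|A\ve|^2\big)\ge c|A|^2 .$$
On $\Sigma_t$ we have $A\ve=-\nabla f=f(\nabla w-\nabla\Theta/\Theta)$, so that
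$$|A\ve|^2\le|A|\,|A\ve|\le f|A||\nabla w|+Cf|A|^2 .$$
Young's inequality and $f\le1$ now give
\begin{equation}\label{coercive}
\Theta P_\Theta+\tfrac12\Theta^2|\nabla w|_a^2\ge c|A|^2-C\big(H^2+f|A|^2\big).
\end{equation}

Put $E=p|\nabla w|^2+p|A|^2+H^2$. For $p\le 1$ we have $pH^2+p|H||\nabla w|\le2\sqrt p\,E$. So Lemma \ref{energy} with $N=\Theta$ and \eqref{coercive} yield
$$\frac{d}{dt}\int h\Phi\le-(c-C\sqrt p)\int hE+Cp\int hf|A|^2+\int v^p\big[2\Phi\zeta\zeta_t+C(\zeta^2+|D\zeta|^2)\big].$$
To estimate the middle term, we multiply the second identity of Proposition \ref{Zprop} by $h$ and integrate:
$$\int hf\tr S^2=\int hfH^2-\int\langle SZ-HZ,\nabla h\rangle .$$
Since $|\nabla h|\le ph|\nabla w|+2v^p|\zeta||D\zeta|$, it follows that
\begin{align*}
p\int hf|A|^2&\le C\int\big(phH^2+p^2h|A||\nabla w|+pv^p|\zeta||D\zeta||A|\big)\\
&\le Cp\int hE+C\int v^p|D\zeta|^2 .
\end{align*}
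The proposition follows when $p_1$ is small enough.
\end{proof}

We now let the test function depend on the height. This produces the decay rate $\lambda^2/p$.

\begin{proposition}\label{decay}
After decreasing $p_1$, there are constants $c_1,C_1>0$, depending only on $n,\Phi,\Psi$, with the following property. For $0<p\le p_1$, $\lambda>0$ and every test function $\chi(x,t)\ge0$,
\begin{align*}
\frac{d}{dt}\int v^pe^{2\lambda z}\chi^2\Phi\le{}&\int v^pe^{2\lambda z}\Big(2\chi\chi_t+C_1|D\chi|^2+C_1\chi^2-c_1\frac{\lambda^2}{p}\chi^2\Big)\Phi\\
&+C_1\frac{\lambda^2}{p^2}\int e^{2\lambda z}\chi^2 .
\end{align*}
\end{proposition}

\begin{proof}
Let $\zeta=e^{\lambda z}\chi$ and $h=v^p\zeta^2$. Expanding $\int\Div(hZ)=0$ by means of \eqref{Zder} and Proposition \ref{Zprop}, we get
$$\lambda\int h\le C\int h\big(p|\nabla w|+f|H|+\lambda f\big)+C\int fv^pe^{2\lambda z}\chi|D\chi| .$$
Multiply by $\lambda/p$ and use
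\begin{gather*}
C\lambda|\nabla w|\le\frac{\lambda^2}{2p}+\frac{C^2}{2}p|\nabla w|^2,\qquad \frac\lambda pf|H|\le H^2+\frac{\lambda^2}{p^2}f,\\
\frac\lambda pf\chi|D\chi|\le|D\chi|^2+\frac{\lambda^2}{p^2}f\chi^2 .
\end{gather*}
Since $p\le1$ and $fv^p=\Theta^pf^{1-p}\le C$, the result is
$$\frac{\lambda^2}{p}\int h\le C\int h\big(p|\nabla w|^2+H^2\big)+C\int v^pe^{2\lambda z}|D\chi|^2+C\frac{\lambda^2}{p^2}\int e^{2\lambda z}\chi^2 .$$
We add a small multiple of this inequality to that of Proposition \ref{small}, in which $|D\zeta|^2=e^{2\lambda z}(|D\chi|^2+\lambda^2\chi^2)$. If $p_1$ is small, the error $C\lambda^2\int h$ is at most half of the gain $c\lambda^2p^{-1}\int h$.
\end{proof}

\subsection{The estimate}
We first prove the gradient bound in a normalized form.

\begin{theorem}\label{normalized}
Let $M\ge e$ and $R=\sqrt{\log M}$. If $u$ is a solution on $\overline{B_R(0)}\times[0,1]$ with $0\le u\le M$, then $\log W(0,1)\le\Lambda M^2$, where $\Lambda=\Lambda(n,\Phi,\Psi)$.
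\end{theorem}

\begin{proof}
\emph{Step 1: choice of a point.} Let $d(x,t)=\min\{1-|x|/R,\ t\}$, and let $(x_0,t_0)$ be a maximum point of $d^3\log W$. Put $d_0=d(x_0,t_0)\le1$ and $L=\log W(x_0,t_0)$. Since $\log W(0,1)\le d_0^3L$, it suffices to show that
\begin{equation}\label{contra}
d_0^3L\ge\Lambda M^2
\end{equation}
is impossible when $\Lambda\ge e$ is large. Assume \eqref{contra}. Then each of $\Lambda$, $M^2$ and $d_0^{-1}$ is at most $L$. Put
$$r=\frac{Rd_0}{2},\qquad\tau=\frac{d_0}{2},\qquad\delta=\frac{d_0}{6L},\qquad \mathcal D=\overline{B_r(x_0)}\times[t_0-\tau,t_0].$$
We have $d\ge d_0/2$ on $\mathcal D$, and $d\ge d_0-\delta$ on $Q_\delta=Q_\delta(x_0,t_0)$. As $(1-\frac1{6L})^{-3}\le1+\frac1L$, the choice of $(x_0,t_0)$ gives
\begin{equation}\label{upper}
\log W\le8L\ \text{ on }\mathcal D,\qquad\log W\le L+1\ \text{ on }Q_\delta .
\end{equation}
The set $\mathcal D$ is covered by at most $CR^n/d_0$ cylinders $Q_{d_0/4}(x,t)$ with $(x,t)\in\mathcal D$, and $u$ is defined on each $Q_{d_0/2}(x,t)$. By Lemma \ref{area} and $R\le M$,
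\begin{equation}\label{areaD}
\mu(\mathcal D)\le CR^nM^2\le CL^{n+1}.
\end{equation}
We now fix the parameters
$$s=(6n+8)\log L,\qquad p=\frac sL,\qquad\lambda=\frac{s}{4M}.$$
Since $L\ge\Lambda$, we have $p\le p_1$ when $\Lambda$ is large.

\emph{Step 2: a lower bound.} By \eqref{upper}, $W^{p_0}\le e^{(p_0-p)(L+1)}W^p$ on $Q_\delta$. Proposition \ref{meanvalue} therefore gives
\begin{equation}\label{lower}
\iint_{Q_\delta}W^p\,d\mu\,dt\ge c\,\delta^{n+2}e^{s}.
\end{equation}

\emph{Step 3: the space-time cut-off function.} Choose $\eta(x,t)\in[0,1]$ equal to $1$ on $B_{r/2}(x_0)\times[t_0-\tau/2,t_0]$ and to $0$ near the parabolic boundary of $\mathcal D$, with $|\eta_t|+|D\eta|^2\le Cd_0^{-2}\le CL^2$. Let
$$\chi=\eta e^\varphi,\qquad\varphi=-20s\Big(\frac{|x-x_0|^2}{r^2}+\frac{t_0-t}{\tau}\Big).$$
We claim that, for large $\Lambda$,
\begin{equation}\label{HJ}
2\varphi_t+2C_1|D\varphi|^2+C_1\le c_1\frac{\lambda^2}{p}\quad\text{on }\mathcal D .
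\end{equation}
Let $y=L/M^2$, so that $y\ge\Lambda d_0^{-3}\ge e$. The right side of \eqref{HJ} equals $c_1sy/16$, and the left side is at most $Cs(\tau^{-1}+sr^{-2})$. We have $\tau^{-1}\le2y/\Lambda$. Also $\log L=\log y+2R^2\le3R^2\log y$, and so
$$\frac{s}{r^2}\le\frac{C\log y}{d_0^2}\le C\Big(\frac y\Lambda\Big)^{2/3}\log y\le C\Lambda^{-2/3}y .$$
This proves \eqref{HJ}.

\emph{Step 4: an upper bound.} By Proposition \ref{decay} and \eqref{HJ},
$$\frac{d}{dt}\int v^pe^{2\lambda z}\chi^2\Phi\le C\int v^pe^{2\lambda z}e^{2\varphi}\big(|\eta_t|+|D\eta|^2\big)+C_1\frac{\lambda^2}{p^2}\int e^{2\lambda z}\chi^2 .$$
Where the derivatives of $\eta$ do not vanish we have $\varphi\le-5s$. There $v^pe^{2\varphi}\le Ce^{8s-10s}\le C$, by \eqref{upper}. Moreover $\chi\le1$, $\lambda/p\le L$, and $1\le e^{2\lambda z}\le e^{s/2}$ on $\Sigma_t$. We integrate from the time $t_0-\tau$, at which $\chi=0$, and use \eqref{areaD}:
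$$\int_{\Sigma_t}W^p\chi^2\le Ce^{s/2}L^2\mu(\mathcal D)\le Ce^{s/2}L^{n+3}\qquad\text{for }t_0-\tau\le t\le t_0 .$$
On $Q_\delta$ we have $\eta=1$ and $\varphi\ge-20s/(6L^2)\ge-4$. Hence
$$\iint_{Q_\delta}W^p\,d\mu\,dt\le C\delta^2e^{s/2}L^{n+3}.$$
Comparing with \eqref{lower} and using $\delta^{-1}\le6L^2$, we arrive at
$$L^{3n+4}=e^{s/2}\le C\delta^{-n}L^{n+3}\le CL^{3n+3}.$$
Thus $\Lambda\le L\le C$, with $C$ independent of $\Lambda$. This is a contradiction for large $\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{grad}]
By passing to slightly smaller cylinders and taking a limit, we may assume that $u$ is smooth on $\overline{B_r(x_0)}\times[0,T]$. Put
$$\ell=\log\Big(e+\frac\omega r\Big),\qquad\theta=\min\Big\{T,\frac{r^2}{2\ell}\Big\},\qquad M=e+\frac{\omega}{\sqrt\theta}.$$
Since $r^2/\theta\ge2\ell\ge2$, we have
$$\log M\le\ell+\tfrac12\log(r^2/\theta)\le r^2/\theta .$$
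So the function $\theta^{-1/2}\big(u(x_0+\sqrt\theta\,x,\ T-\theta+\theta t)-\inf u\big)$ is defined on $\overline{B_R(0)}\times[0,1]$ with $R=\sqrt{\log M}$. It takes values in $[0,M]$, and its driving force satisfies $\sqrt\theta\,|\sigma|\le1$. Theorem \ref{normalized} gives $\log W(x_0,T)\le C(1+\omega^2/\theta)$, which implies \eqref{gradest}.
\end{proof}

\section{Interior estimates on higher order derivatives}\label{higher}

Equation \eqref{pde} has the form $u_t=b^{ij}(Du)u_{ij}+b(Du)$, with smooth coefficients and $(b^{ij})$ positive definite. For such equations we use the H\"older gradient estimate of Ladyzhenskaya and Ural'tseva, see \cite[Chapter VI]{LSU68} or \cite[Chapter XII]{Lie96}. It states that if $u$ is a smooth solution in $Q_1$ with $|Du|\le K$, then $Du$ is H\"older continuous in $Q_{3/4}$. The exponent and the norm are controlled by $n$, $K$, and the ellipticity constants and $C^1$ norms of the coefficients on the ball of radius $K$.

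\begin{theorem}\label{higherest}
Let $\Psi$ be admissible, and let $u$ be a smooth solution of \eqref{pde} in $Q_{2r}$ with $|\sigma|r\le1$ and $\osc u\le Kr$. Then for every $k\ge1$,
$$\sup_{Q_{r/2}}|D^ku|\le C(n,\Phi,\Psi,k,K)\,r^{1-k}.$$
\end{theorem}

\begin{proof}
Rescale so that $r=1$ and $|\sigma|\le1$. For $(x,t)\in Q_1$ we have $Q_1(x,t)\subset Q_2$, so Theorem \ref{grad} bounds $|Du|$ on $Q_1$. By the estimate quoted above, $b^{ij}(Du)$ and $b(Du)$ have controlled H\"older norms in $Q_{3/4}$. The interior Schauder estimates, applied repeatedly, give the result.
\end{proof}

Time derivatives are then bounded through the equation. Our approximating flows come from the following standard fact.

\begin{lemma}\label{periodic}
If $u_0$ is smooth and periodic with respect to a lattice in $\R^n$, then \eqref{pde} has a unique smooth periodic solution on $\R^n\times[0,\infty)$ with initial value $u_0$.
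\end{lemma}

\begin{proof}
On the torus, the equation has a unique smooth solution for a short time. Each derivative $u_k$ satisfies a linear parabolic equation without zeroth order term, so $\sup|u_k|$ does not increase. Also $|u|\le\sup|u_0|+|b(0)|t$ by the maximum principle. The H\"older gradient estimate and the Schauder estimates then bound all derivatives on finite time intervals, and the solution extends for all time.
\end{proof}

\section{Proof of Theorem \ref{main} and further consequences}\label{proofs}

\begin{proof}[Proof of Theorem \ref{main}]
For $j\ge1$, take a mollification of $u_0$, with radius at most $1/j$, that is within $1/j$ of $u_0$ on $B_j(0)$. Let $u_0^j$ be a smooth function, of period $4j$ in each variable, that agrees with this mollification on $B_j(0)$. Let $u^j$ be the solution given by Lemma \ref{periodic}. By Lemma \ref{height},
\begin{equation}\label{mod}
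|u^j(x,t)-u_0^j(x)|\le\rho(t)+\osc_{B_{\rho(t)}(x)}u_0^j .
\end{equation}
So the $u^j$ are bounded on each compact subset of $\R^n\times[0,\infty)$, uniformly in $j$. By Theorem \ref{higherest}, all their derivatives are uniformly bounded on each compact subset of $\R^n\times(0,\infty)$. A diagonal subsequence converges in $C^\infty_{\rm loc}(\R^n\times(0,\infty))$ to a solution $u$. Inequality \eqref{mod} passes to the limit. Since $u_0$ is locally uniformly continuous, $u(\cdot,t)\to u_0$ locally uniformly as $t\to0$.

Now let $u_0$ be locally Lipschitz, and let $x$ range over a bounded set. In the rest of this proof, $K$ denotes constants that may also depend on this set, on $u_0$ and on $\sigma$. For small $t$, Lemma \ref{height} shows that the oscillation of $u$ on $B_{\sqrt t}(x)\times(0,t]$ is at most $K\sqrt t$. Theorem \ref{grad} with $r=\sqrt t$ gives $|Du(x,t)|\le K$. Thus $Du$ is locally bounded up to $t=0$. Finally, we apply Lemma \ref{height} with initial time $t_1$. It gives $|u(x,t_2)-u(x,t_1)|\le K\sqrt{t_2-t_1}$ for $0\le t_1\le t_2\le1$. Since $u$ is smooth for $t>0$, the proof is complete.
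\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(i) Fix $(x,t)$. For all large $r$, the oscillation of $u$ on $Q_{2r}(x,t)$ is at most $10Kr$. Theorem \ref{higherest} with $k=2$ and $r\to\infty$ gives $D^2u(x,t)=0$. Then $u_t=0$ by \eqref{pde}.

(ii) Let $u^\lambda(x,t)=\lambda^{-1}u(\lambda x,\lambda^2t)$. By Lemma \ref{height} and Theorem \ref{higherest}, every sequence $\lambda\to\infty$ has a subsequence along which $u^\lambda$ converges in $C^\infty_{\rm loc}(\R^n\times(0,\infty))$. Each limit $U$ is a solution with $|U-g|\le K\sqrt t$, where $K$ depends on the Lipschitz constant of $g$. By Theorem \ref{higherest}, $|DU|$ and $\sqrt t\,|D^2U|$ are bounded.

Let $U_1$, $U_2$ be two such limits. On $\R^n\times[\varepsilon,T]$ their difference is a bounded solution of a linear parabolic equation with bounded coefficients and no zeroth order term. By the maximum principle, $|U_1-U_2|\le2K\sqrt\varepsilon$ there. Letting $\varepsilon\to0$ gives $U_1=U_2$. So the whole family $u^\lambda$ converges, and its limit is invariant under the rescaling.
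\end{proof}

It remains to see that the dependence on $\omega^2/T$ in \eqref{gradest} cannot be improved. For the isotropic flow this is due to \cite{CM04}. Letting $r\to\infty$ in Theorem \ref{grad}, we find that entire solutions with $\sigma=0$ and $|u|\le M$ satisfy $\log W(\cdot,1)\le C(1+M^2)$.

\begin{proposition}\label{sharp}
Let $\Phi$ be any anisotropy, $\Psi$ any mobility, and $\sigma=0$. For all large $M$ there is a smooth entire solution with $|u|\le M$ and $\sup|Du(\cdot,1)|\ge e^{M^2/(64\beta)}$.
\end{proposition}

\begin{proof}
Let $\rho=\rho(1)$, $M\ge20\rho$ and $\varepsilon=\rho e^{-M^2/(64\beta)}$. Choose a smooth periodic function $u_0(x_1)$ with $|u_0|\le M$, and with $u_0=\pm M$ for $\varepsilon\le\pm x_1\le3\rho$. The solution $u$ of Lemma \ref{periodic} depends only on $(x_1,t)$ and satisfies $|u|\le M$. By Lemma \ref{height}, $\pm u(\pm2\rho,t)>M/2$ for $t\le1$.

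Let $k=M/(8\beta)$, and consider the two functions
$$G_\pm=\pm x_1-\varepsilon-2\rho\,e^{\beta k^2t}\,\frac{\cosh(kz)}{\cosh(kM/2)}$$
on the part of the flow where $|x_1|\le2\rho$, $|z|\le M/2$ and $t\le1$. This part does not meet $\{|x_1|=2\rho\}$. We have $G_\pm\le0$ where $t=0$ or $|z|=M/2$, and the right side of \eqref{ambient} is negative. So $G_\pm\le0$ throughout. At $t=1$, the points of this part with $|z|\le M/4$ therefore satisfy
$$|x_1|\le\varepsilon+4\rho\,e^{\beta k^2-kM/4}=5\varepsilon .$$
Thus $u(\cdot,1)$ takes both values $\pm M/4$ in $[-5\varepsilon,5\varepsilon]$. Its slope is somewhere at least $M/(20\varepsilon)\ge e^{M^2/(64\beta)}$.
\end{proof}

\end{document}
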